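\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\tP}{\widetilde P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}

\title{Entrywise Backward Stability for Polynomial Eigenvalue Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linearization and scaling aim at eigenpairs of a matrix polynomial that become exact when each coefficient is changed by a small multiple of its norm. We prove that a much stronger requirement can be met. Each entry of each coefficient is changed by a small multiple of itself, and one perturbation serves for the whole spectrum.

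Given a regular $n\times n$ matrix polynomial of degree $d$, our randomized algorithm computes all eigenvalues of a single polynomial within entrywise relative distance $\delta$ of it, together with right and left eigenvectors for the finite nonzero ones. Every eigenvalue and every eigenvector component has relative error at most $\delta$, and every computed eigenpair has entrywise backward error at most $\delta$. The algorithm uses words of $O(\log(dn/\delta))$ bits and, up to logarithmic factors, $O(dn^4+d^2n^3)$ operations. Neither bound depends on the magnitudes of the entries, and nothing is assumed about normality, conditioning, or eigenvalue separation. The case $d=1$ includes the nonsymmetric eigenvalue problem.
\end{abstract}

\section{Introduction}

Consider a matrix polynomial
\begin{equation}\label{eq:P}
 P(\lambda)=\sum_{k=0}^d P_k\lambda^k,\qquad P_k\in\C^{n\times n},\quad d\ge1,
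\end{equation}
whose determinant does not vanish identically, and put $N=dn$. Such a \emph{regular} polynomial has $N$ \emph{eigenvalues}: the zeros of $\det P$, and infinity with multiplicity $N-\deg\det P$. Right and left \emph{eigenvectors} for a finite eigenvalue $\lambda$ are nonzero solutions of $P(\lambda)x=0$ and $y^*P(\lambda)=0$.

How strong a guarantee can an eigensolver offer for every $P$? The customary goal \cite{Tisseur} is \emph{coefficientwise} backward stability: each computed eigenpair should be exact for some $P+\Delta P$ with
\begin{equation}\label{eq:coef}
 \|\Delta P_k\|_2\le\delta\|P_k\|_2,\qquad 0\le k\le d .
\end{equation}
The uncertainty caused by storing $P$ in floating point is far smaller. It is described by the \emph{entrywise} bounds
\begin{equation}\label{eq:entry}
 |\Delta P_k|\le\delta|P_k|,\qquad 0\le k\le d,
\end{equation}
where absolute values and inequalities act entry by entry. Condition \eqref{eq:entry} preserves every zero. It is also unaffected when $P(\lambda)$ is replaced by $D_1P(\kappa\lambda)D_2$ with nonsingular diagonal $D_1,D_2$ and $\kappa\ne0$. A method satisfying \eqref{eq:entry} therefore satisfies \eqref{eq:coef}, up to a factor $\sqrt n$, for all such scalings at once.

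\begin{example}
For small $\epsilon>0$, the pencil
\[
 \begin{bmatrix}1&1&1\\1&\epsilon&2\epsilon\\1&3\epsilon&\epsilon\end{bmatrix}-\lambda I
\]
has eigenvalues near $2$, $-1$, and $-3\epsilon/2$. Perturbations of type \eqref{eq:entry} change all three by a relative amount $O(\delta)$. If $\epsilon\ll\delta$, perturbations of type \eqref{eq:coef} can destroy the third completely.
\end{example}

Even \eqref{eq:coef} has been difficult to attain by applying the QZ algorithm to linearizations. For quadratics, Hammarling, Munro, and Tisseur \cite{HMT} treat problems that are not heavily damped, and Zeng and Su \cite{ZengSu} use two pencils for the others. P\'erez \cite{Perez} extends the latter approach to every degree with a family of scaled companion pencils. His bounds are independent of the coefficient norms, but they require a norm ratio that he controls only for exact eigenvectors. He also leaves open how to merge the outputs of the different pencils without losing or repeating an eigenvalue. The single pencils of Van Barel and Tisseur \cite{VBT,TVB} avoid this merging. The analysis in \cite{TVB} assumes that QZ has a graded backward error, and it measures perturbations against the Newton polygon, so that zero coefficients may become nonzero. Unconditional results with one perturbation for all eigenvalues are available relative to the norm of the whole polynomial \cite{AMRVW,DLPV}.

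Entrywise guarantees have been obtained for special classes, including bidiagonal singular value problems \cite{DK}, symmetric matrices with acyclic graphs \cite{DG}, and scalar quadratics \cite{MVD}. For general matrices, there are algorithms with proved convergence and bounded precision \cite{ABBCS,BGKS,Colbrook}, but their errors are normwise. The additive perturbations that regularize the spectrum in \cite{BGKS,SSZ} overwhelm small entries and fill in zero ones.

Our main result, Theorem~\ref{thm:main}, attains \eqref{eq:entry} for every regular matrix polynomial. There is one polynomial $\tP=P+\Delta P$ satisfying \eqref{eq:entry} such that the computed eigenvalues match those of $\tP$ one to one, to relative accuracy $\delta$. Each component of each computed eigenvector has the same relative accuracy. The precision is $O(\log(N/\delta))$ bits, however widely the entries of $P$ vary. We know of no earlier result of this kind for general non-Hermitian matrices, pencils, or matrix polynomials.

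The proof does not use a linearization. We multiply each entry by an independent random factor close to one. As a function of a single entry, the characteristic equation then says that a rational function of $\lambda$ takes a random value. Koebe's theorem, applied to an inverse branch of that function, separates the eigenvalues from one another and from the zeros of the relevant cofactors (Theorem~\ref{thm:reg}). We locate the eigenvalues by subdivision, starting from the tropical eigenvalues and using only accurate values of $|\det\tP|$. Each eigenvector is a suitably chosen column or row of $\tP(\mu)^{-1}$ at a nearby point $\mu$.

Several ingredients have precedents. Smale \cite{Smale} applied Koebe's theorem to inverse branches in his analysis of Newton's method. Cheung and Cucker \cite{CC} bounded componentwise condition numbers of random linear systems by varying one entry at a time. Akian, Bapat, and Gaubert \cite{ABG} related eigenvalues to parametric assignment problems. Subdivision for polynomials given by an evaluation oracle is developed by Imbach and Pan \cite{IP}, and the choice of a good column of the inverse is familiar from inverse iteration \cite{Ipsen}. Further sources are credited where they are used.

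The result is theoretical, and we report no experiments. The required precision is a fixed multiple of $\log(N/\delta)$, as in \cite{Colbrook}, and we have not optimized that multiple. Up to logarithms, the cost equals that of Laguerre's iteration \cite{CS}, which exceeds the cost of QZ when $n$ is large. The perturbation preserves realness and signs, but not symmetry. Zero and infinite eigenvalues are counted, but their eigenvectors are not computed. Finally, we do not decide whether the standard QZ algorithm has a graded backward error.

\section{Preliminaries}

We write $e_i$ for the $i$th coordinate vector, $\one$ for the vector of ones, and $D_c$ for the diagonal matrix with diagonal $c$. All constants implied by $O(\cdot)$ are absolute.

\subsection{Entrywise backward errors}

The \emph{entrywise backward error} $\omega_P(\lambda,x)$ is the least $\delta$ such that $(P+\Delta P)(\lambda)x=0$ for some $\Delta P$ satisfying \eqref{eq:entry}; see \cite{HH} for pencils. The left backward error $\omega_P^{\rm left}(\lambda,y)$ is defined in the same way. Since \eqref{eq:entry} gives $\|\Delta P_k\|_2\le\delta\|P_k\|_F$, the coefficientwise backward error $\eta_P$ of \cite{Tisseur,Perez} satisfies
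\begin{equation}\label{eq:eta}
 \eta_P(\lambda,x)\le\sqrt n\,\omega_P(\lambda,x).
\end{equation}

If one perturbation must serve for all eigenvalues, a small relative error in the output has to be allowed, as Mastronardi and Van Dooren observed \cite{MVD}. Consider $\lambda^2-2\beta\lambda-1$, with $\beta>0$ much smaller than the unit roundoff $u$. The real parts of two floating-point numbers near $1$ and $-1$ add up to an integer multiple of $u$. Their sum therefore cannot approximate $2\beta$ in the relative sense. Our statement about the whole spectrum accordingly has the \emph{elementwise mixed} form of \cite{MVD}.

\subsection{The arithmetic model}

We use binary floating-point arithmetic with unit roundoff $u$ and no overflow or underflow. Arithmetic operations and square roots have relative error at most $u$. Comparisons, multiplication by powers of two, and extraction of exponents are exact. A \emph{word} has $O(\log(1/u))$ bits. Each of the preceding operations counts as one operation. So does drawing a random word, or performing integer arithmetic on words or exponents. If the input exponents are bounded by $E$, the exponents that occur have $O(\log(EN/\delta))$ bits. This is the only way in which the magnitudes of the entries affect the bit cost.

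We use the following consequence of the normwise backward stability of Householder QR and triangular substitution \cite[Theorems 8.5, 19.4, and 19.5]{Higham}.

\begin{lemma}\label{lem:qr}
There is an absolute constant $c_0$ with the following property. Let $S$ have order $n$, with $\|S\|_\infty,\|S^{-1}\|_\infty\le\kappa$ and $\kappa\ge2$. Suppose that $S$ and $s$ are given with normwise relative error at most $u'\ge u$, and that $(n\kappa)^{c_0}u'<1$. Then $S^{-1}s$, $S^{-1}$, and $|\det S|$ can be computed in $O(n^3)$ operations with normwise relative error at most $(n\kappa)^{c_0}u'$. Each further right-hand side costs $O(n^2)$ operations.
\end{lemma}

\subsection{Multiaffine polynomials in random variables}

We call independent complex random variables $z_\alpha$ \emph{$\sigma$-spread} with weights $w_\alpha>0$ if
\[
 \Pr(|z_\alpha-\zeta|\le sw_\alpha)\le s/\sigma
 \qquad\text{for all }\zeta\in\C,\ s>0 .
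\]
A polynomial is \emph{multiaffine} if it has degree at most one in each variable. Part (a) below is the one-variable argument of \cite{CC}.

\begin{lemma}\label{lem:spread}
Let $h$ be a nonzero multiaffine polynomial in $\sigma$-spread variables, and let $t>0$. Then $h\ne0$ almost surely, and the following hold.
\begin{itemize}
\item[(a)] $\Pr(w_\alpha|\partial_\alpha h|>t|h|)\le1/(\sigma t)$ for every $\alpha$.
\item[(b)] If $h$ is homogeneous of degree $k$ and contains the term $b\,z_{\alpha_1}\cdots z_{\alpha_k}$, then
\[
 \Pr\bigl(|h|<t^{-k}|b|\,w_{\alpha_1}\cdots w_{\alpha_k}\bigr)\le k/(\sigma t).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The variables are independent and have no atoms, so $h\ne0$ almost surely. Fix all variables but $z_\alpha$ and write $h=h_0+h_1z_\alpha$. The event in (a) requires $h_1\ne0$ and $|z_\alpha+h_0/h_1|<w_\alpha/t$, which proves (a). For (b), apply (a) successively to $h$, $\partial_{\alpha_1}h$, $\partial_{\alpha_2}\partial_{\alpha_1}h$, and so on. The $k$th derivative is the constant $b$.
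\end{proof}

\subsection{Univalent functions}

We need Koebe's one-quarter theorem and the growth theorem \cite[Chapter 2]{Duren}.

\begin{lemma}\label{lem:koebe}
Let $\psi$ be holomorphic and injective on the open disc of center $a$ and radius $s$. Its image contains the open disc of center $\psi(a)$ and radius $s|\psi'(a)|/4$. If $|z-a|\le\tau s$ with $\tau<1$, then $|\psi(z)-\psi(a)|\le s|\psi'(a)|\,\tau/(1-\tau)^2$.
\end{lemma}

\section{An entrywise stable eigensolver}

We now describe the parts of the algorithm and state the main result. The longer proofs are given in Section~\ref{sec:proofs}. Throughout,
\[
 0<\delta\le\tfrac14,\qquad H=N/\delta .
\]

\subsection{A relative perturbation of the entries}

Let $\alpha=(i,j,k)$ range over the triples for which $p_\alpha=(P_k)_{ij}$ is nonzero. There are at most $n^2(d+1)\le2N^2$ of them. Define $\tP$ by replacing $p_\alpha$ with
\[
 a_\alpha=p_\alpha(1+\delta\xi_\alpha),
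\]
where the $\xi_\alpha$ are independent and uniform on $[-\frac12,\frac12]$. The $a_\alpha$ are $(\delta/2)$-spread with weights $|p_\alpha|$. The algorithm draws only the leading bits of each $\xi_\alpha$, and the remaining bits are treated as a rounding error. Put
\[
 f(\lambda)=\det\tP(\lambda),\qquad
 \rho=\frac{\delta^2}{128N^4},\qquad
 \gamma=\frac{\rho}{16N^2}.
\]

The first theorem shows that this perturbation regularizes the spectrum in a relative sense, for every sparsity pattern and every distribution of magnitudes.

\begin{theorem}\label{thm:reg}
With probability at least $1-\delta/8$, the polynomial $\tP$ is regular and has the following properties.
\begin{itemize}
\item[(a)] Every finite nonzero eigenvalue $\lambda_*$ is simple, and it is the only eigenvalue in the disc $|\lambda-\lambda_*|<\gamma|\lambda_*|$. Moreover, $|p_\alpha\,\partial\lambda_*/\partial a_\alpha|\le4|\lambda_*|/\rho$ for all $\alpha$.
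\item[(b)] Let $\mu\ne0$ and $f(\mu)\ne0$, and let $0<\tau\le1/(10N)$. Suppose that, for some $\alpha=(i,j,k)$,
\[
 \bigl|p_\alpha\mu^k\,(\tP(\mu)^{-1})_{ji}\bigr|\ge\frac1{\tau\rho}.
\]
Then $\tP$ has a finite nonzero eigenvalue $\lambda_*$, with right and left eigenvectors $x$ and $y$, such that $|\mu-\lambda_*|\le5\tau|\lambda_*|$ and
\[
 |\tP(\mu)^{-1}e_i-x|\le10N\tau|x|,\qquad
 |\tP(\mu)^{-*}e_j-y|\le10N\tau|y| .
\]
\end{itemize}
\end{theorem}

\subsection{Tropical eigenvalues}

Choose integers $\ell_\alpha$ with $|\ell_\alpha-\log_2|p_\alpha||\le1$. The full expansion of $f$ consists of terms $\pm a_{\alpha_1}\cdots a_{\alpha_n}\lambda^k$, no two of which contain the same set of variables. Let $T_k$ be the largest value of $\ell_{\alpha_1}+\dots+\ell_{\alpha_n}$ among the terms of degree $k$, with $T_k=-\infty$ if there are none. Since $P$ is regular, there is at least one term. The function
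\[
 T(s)=\max_{0\le k\le N}(T_k+ks)
\]
is convex and piecewise linear. Its at most $N$ breakpoints are the logarithms of the \emph{tropical eigenvalues} \cite{ABG}. Denote its smallest and largest slopes by $m_0$ and $N-m_\infty$.

The value $T(s)$ and a line attaining it are found by solving an assignment problem with weights $\max_k(\ell_{(i,j,k)}+ks)$. This takes $O(dn^2+n^3)$ integer operations. Following \cite{ES}, we find the two extreme lines at $s=\pm(2n\max|\ell_\alpha|+1)$ and then repeatedly evaluate $T$ where two neighboring known lines meet. Each evaluation confirms a breakpoint or yields a new slope, so $O(N)$ evaluations determine $T$.

\begin{proposition}\label{prop:trop}
Let $R=\lceil8n\log_2H\rceil$. With probability at least $1-\delta/8$, the eigenvalues $0$ and $\infty$ of $\tP$ have multiplicities $m_0$ and $m_\infty$, and for every other eigenvalue $\lambda$ the number $\log_2|\lambda|$ is within $R$ of a breakpoint of $T$.
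\end{proposition}

\begin{proof}
Write $f=\sum f_k\lambda^k$. Each $f_k$ is multiaffine and homogeneous of degree $n$ in the $a_\alpha$, with at most $(2N)^n$ terms. Apply Lemma~\ref{lem:spread}(b) with $t=32H^2$ to each nonzero $f_k$. Except with probability $(N+1)2n/(\delta t)\le\delta/8$,
\[
 (64H^2)^{-n}2^{T_k}\le|f_k|\le(8N)^n2^{T_k},\qquad0\le k\le N .
\]
This gives the two multiplicities. Suppose that $s=\log_2|\lambda|$ is farther than $R$ from every breakpoint, and let $k$ be the slope of $T$ at $s$. The same line is maximal at $s\pm R$, so $T_l+ls\le T(s)-|l-k|R$ for all $l$. Since $H\ge4N$,
\[
 \sum_{l\ne k}|f_l\lambda^l|\le4(8N)^n2^{T(s)-R}<(64H^2)^{-n}2^{T(s)}\le|f_k\lambda^k|.
\]
Hence $f(\lambda)\ne0$.
\end{proof}

\subsection{Evaluation at a point}

For $\lambda\ne0$, we compute from $P$ a matrix $W$, whose entries are zero or powers of two, such that
\begin{equation}\label{eq:W}
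 2\sum_k|P_k||\lambda|^k\le W\le8\sum_k|P_k||\lambda|^k .
\end{equation}
It has a nonzero transversal because $P$ is regular. The matrix $A=\tP(\lambda)$ satisfies $|A|\le W$. Its entries in the nonzero positions of $W$ are $\sigma$-spread with weights $W_{ij}$ and $\sigma=\delta/(16(d+1))$. To see this, condition on all terms of $A_{ij}$ except the one with the largest $|p_\alpha\lambda^k|$.

\begin{proposition}\label{prop:eval}
There is an absolute constant $C_1$ with the following property. Let $W$ be an $n\times n$ matrix of zeros and powers of two that has a nonzero transversal. Let $A$ be a random matrix with $|A|\le W$ whose entries in the nonzero positions of $W$ are $\sigma$-spread with weights $W_{ij}$. Let $0\ne b\in\{0,1\}^n$, $G\ge\max(2,n,1/\sigma)$, and $u\le G^{-C_1}$.

A procedure is given $W$, $b$, and any floating-point matrix $\widehat A$ with $|\widehat A-A|\le G^{-C_1}W$. With probability at least $1-1/G$, the matrix $A$ is nonsingular and the procedure returns
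\begin{itemize}
\item[(a)] every component of $A^{-1}b$ with relative error at most $1/G$;
\item[(b)] if $b=\one$, also $|\det A|$ with relative error at most $1/G$, and all the numbers $W_{ij}|(A^{-1})_{ji}|$ with absolute error at most $1/G$.
\end{itemize}
It takes $O(n^4)$ operations if all numbers are one word long. It takes $O(n^3\log2n)$ operations if some intermediate numbers may occupy several words, every word operation being counted.
\end{proposition}

\subsection{An exclusion test}

Given $\lambda_0\in\C$ and $0\le r_1<r_2$, consider the region $\mathcal A$ and its enlargement $\mathcal A^+$:
\[
 \mathcal A=\{r_1\le|\lambda-\lambda_0|\le r_2\},\qquad
 \mathcal A^+=\{r_1/3\le|\lambda-\lambda_0|\le3r_2\}.
\]
Put $q=6+\lceil2\log_2N\rceil$, $s_1=q\ln r_1$, $s_2=q\ln r_2$, and
\[
 F(s,\theta)=\sum_{\zeta^q=\exp(s+\ii\theta)}\ln|f(\lambda_0+\zeta)| .
\]
For integers $0\le j\le\log_2N$, define
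\[
 X_j(\theta)=F(s_2+j+1,\theta)-F(s_2+j,\theta)-F(s_1-j,\theta)+F(s_1-j-1,\theta),
\]
omitting the last two terms if $r_1=0$. All points at which $f$ is evaluated lie in $\mathcal A^+$.

\begin{proposition}\label{prop:test}
Let $f$ be any nonzero polynomial of degree at most $N$.
\begin{itemize}
\item[(a)] If $f$ has no zero in $\mathcal A^+$, then $|X_j(\theta)|\le1/8$ for all $j$ and $\theta$.
\item[(b)] If $f$ has a zero in $\mathcal A$ and $\theta$ is uniform on $[0,2\pi)$, then $\Pr(X_j\ge1/2)\ge10^{-5}$ for some $j$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\lambda_l$ be the zeros of $f$, put $v_l=q\ln|\lambda_l-\lambda_0|$, and let $d_l$ be the distance from $v_l$ to $[s_1,s_2]$. Up to an additive constant that cancels in $X_j$,
\[
 F(s,\theta)=\sum_l\ln\bigl|\ee^{s+\ii\theta}-(\lambda_l-\lambda_0)^q\bigr|
 =\sum_l\bigl(\max(s,v_l)+\chi_l(s,\theta)\bigr).
\]
Here $\chi_l=\ln|1-\ee^{-|s-v_l|}\ee^{\ii(\theta-\theta_l)}|$ for some angle $\theta_l$. Its Fourier series shows that $\chi_l$ has mean zero and root mean square at most $\ee^{-|s-v_l|}$. Also, $|\chi_l|\le2\ee^{-|s-v_l|}$ when $|s-v_l|\ge1$.

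The terms $\max(s,v_l)$ contribute to $X_j$ a number in $[0,1]$, which equals $1$ if $d_l\le j$ and $0$ if $d_l\ge j+1$. Each value of $s$ occurring in $X_j$ satisfies $|s-v_l|\ge d_l-j-1$.

In case (a), every $d_l$ is at least $q$. Hence $|X_j|\le8N\ee^{j+1-q}\le1/8$.

In case (b), let $n_j$ be the number of $l$ with $d_l\le j$, and choose the integer $j\ge0$ that maximizes $2^{-j}n_j$. As $n_0\ge1$, we have $j\le\log_2N$ and $n_j\ge1$. Moreover, $n_{j+k}\le2^kn_j$ for all $k\ge0$. It follows that $n_j\le\E X_j\le2n_j$ and
\[
 \sum_l\min(1,\ee^{j+1-d_l})\le n_{j+1}+\sum_{k\ge2}n_{j+k}\ee^{2-k}\le18n_j .
\]
By Minkowski's inequality, $(\E X_j^2)^{1/2}\le2n_j+4\cdot18n_j=74n_j$. The Cauchy--Schwarz inequality now gives
\[
 n_j\le\E X_j\le n_j/2+74n_j\Pr(X_j\ge n_j/2)^{1/2}.
\]
The probability is therefore at least $148^{-2}>10^{-5}$.
\end{proof}

To \emph{test} $\mathcal A$, we draw $L$ independent angles and compute $\exp X_j(\theta)$ for each of them and each $j$. This number is a product and quotient of at most $4q$ values of $|f|$. We \emph{accept} $\mathcal A$ if some computed value is at least $4/3$. Errors up to $1/20$ in $X_j$ do not affect the decision in case (a), or when $X_j\ge1/2$.

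\subsection{The resulting algorithm}

A \emph{cell of level $\ell\in\mathbb Z$} is the image of a closed dyadic square of side $2^\ell$ under the map $(s,\theta)\mapsto2^s\ee^{2\pi\ii\theta}$. Its \emph{center} $\mu$ is the image of the center of the square. Squares with the same image give the same cell, so cells of level $\ell\ge0$ are annuli.

Each cell is contained in a \emph{test region} $\mathcal A$. For $\ell\ge-7$, this is the smallest annulus about the origin that contains the cell. For $\ell\le-8$, it is the disc $|\lambda-\mu|\le4\cdot2^\ell|\mu|$. The enlarged regions do not contain the origin, and any point lies in $O(1)$ enlarged regions of a given level. Set
\[
 \varepsilon=\frac{\delta}{40d},\qquad
 \varepsilon_0=\frac{\varepsilon\gamma^2}{320N},\qquad
 \ell_0=\lceil\log_2R\rceil,\qquad
 \ell_1=\lfloor\log_2(\varepsilon_0/13)\rfloor .
\]

\begin{algorithm}\label{alg}
All evaluations use Proposition~\ref{prop:eval}. The parameters $L=O(\log H)$ and $G=H^{O(1)}$ are fixed in Section~\ref{sec:mainproof}.
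\begin{enumerate}
\item Draw the $\xi_\alpha$. Compute $m_0$, $m_\infty$, and the breakpoints of $T$. Activate every cell of level $\ell_0$ containing a point $\lambda$ with $\log_2|\lambda|$ within $R$ of a breakpoint.
\item For $\ell=\ell_0,\ell_0-1,\ldots,\ell_1$, test the region of every active cell of level $\ell$. If $\ell>\ell_1$, activate the cells of level $\ell-1$ contained in the accepted cells.
\item List the centers $\mu$ of the accepted cells of level $\ell_1$, skipping a center if it is within $\gamma|\mu|/4$ of one already listed.
\item For each listed $\mu$, put $A=\tP(\mu)$ and choose $(i,j)$ to maximize the computed value of $W_{ij}|(A^{-1})_{ji}|$. Return the computed values $\widehat\lambda$, $\widehat x$, $\widehat y$ of $\mu$, $A^{-1}e_i$, $A^{-*}e_j$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $P$ be any regular matrix polynomial \eqref{eq:P}, let $0<\delta\le1/4$, and put $H=dn/\delta$. Run Algorithm~\ref{alg} with significands of $\lceil C\log_2H\rceil$ bits.

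With probability at least $1-\delta$, it returns integers $m_0,m_\infty$ and $m=dn-m_0-m_\infty$ triples $(\widehat\lambda_l,\widehat x_l,\widehat y_l)$ for which the following hold.
\begin{itemize}
\item[(a)] There is one regular polynomial $\tP$ with
\[
 |\tP_k-P_k|\le\delta|P_k|,\qquad0\le k\le d,
\]
whose eigenvalues are $0$ with multiplicity $m_0$, $\infty$ with multiplicity $m_\infty$, and $m$ distinct nonzero numbers $\lambda_l$. The latter have right and left eigenvectors $x_l,y_l$ such that
\[
 |\widehat\lambda_l-\lambda_l|\le\delta|\lambda_l|,\qquad
 |\widehat x_l-x_l|\le\delta|x_l|,\qquad
 |\widehat y_l-y_l|\le\delta|y_l| .
\]
If $P$ is real, so is $\tP$.
\item[(b)] For every $l$,
\[
 \omega_P(\widehat\lambda_l,\widehat x_l)\le\delta,\qquad
 \omega_P^{\rm left}(\widehat\lambda_l,\widehat y_l)\le\delta .
\]
\end{itemize}
The algorithm takes $O((dn^4+d^2n^3)\log^5H)$ operations. If no multiword numbers are allowed, the same conclusions hold with $O((dn^5+d^2n^3)\log^5H)$ operations.
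\end{theorem}

By \eqref{eq:eta}, part (b) gives coefficientwise backward stability as well. Part (a) shows that no eigenvalue is lost or repeated. It also shows that any eigenvalue which the entries of $P$ determine to high relative accuracy is computed to high relative accuracy.

\begin{corollary}
Let $A\in\C^{n\times n}$ be arbitrary. With words of $O(\log(n/\delta))$ bits and $O(n^4\log^5(n/\delta))$ operations, one can compute, with probability at least $1-\delta$, all eigenvalues of a matrix $\widetilde A$ satisfying $|\widetilde A-A|\le2\delta|A|$, and right eigenvectors for the nonzero ones. Every eigenvalue and every eigenvector component has relative error at most $\delta$.
\end{corollary}

\begin{proof}
For $P=A-\lambda I$, the algorithm has $\tP=A'-\lambda D$ with $D$ diagonal, $|A'-A|\le\delta|A|/2$, and $|D-I|\le\delta I/2$. Take $\widetilde A=D^{-1}A'$.
\end{proof}

\section{Perturbation and rounding error bounds}\label{sec:proofs}

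We first prove Theorem~\ref{thm:reg}. We then prove Proposition~\ref{prop:eval} in three subsections and finally combine the results.

\subsection{Regularization of the spectrum}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
By Lemma~\ref{lem:spread}, $\tP$ is almost surely regular. Let $\Gamma_{ij}(\lambda)$ denote its cofactors. For $\alpha=(i,j,k)$, put
\[
 h_\alpha=\partial f/\partial a_\alpha=\lambda^k\Gamma_{ij}.
\]
Whenever $h_\alpha\not\equiv0$, we can write
\begin{equation}\label{eq:phi}
 f=h_\alpha\cdot(a_\alpha-\phi_\alpha),
\end{equation}
where $\phi_\alpha$ is a rational function of degree at most $N$. We regard it as a map of the Riemann sphere.

Let $Z_\alpha$ consist of $0$, $\infty$, and the zeros of those cofactors in row $i$ or column $j$ that do not vanish identically. It contains all zeros of $h_\alpha$. Let $V_\alpha$ consist of $\phi_\alpha(Z_\alpha)$ and the critical values of $\phi_\alpha$. Then $V_\alpha$ has at most $(2+2nN)+(2N-2)\le4N^2$ elements.

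Neither $\phi_\alpha$ nor any cofactor in row $i$ or column $j$ involves $a_\alpha$. Thus $V_\alpha$ is independent of $a_\alpha$. Except with probability $2N^2\cdot4N^2\cdot2\rho/\delta=\delta/8$, every disc
\[
 \mathbb D_\alpha=\{z:|z-a_\alpha|<\rho|p_\alpha|\}
\]
is therefore disjoint from the corresponding $V_\alpha$. We assume this from now on.

Suppose that $\phi_\alpha(\mu)\in\mathbb D_\alpha$ for some $\mu$. Then $\phi_\alpha$ is not constant, because $\phi_\alpha(0)\in V_\alpha$. Since $\mathbb D_\alpha$ contains no critical value, $\phi_\alpha$ has an inverse branch $\psi$ on $\mathbb D_\alpha$ with $\psi(\phi_\alpha(\mu))=\mu$. This branch is injective and omits $Z_\alpha$, so it is holomorphic. By \eqref{eq:phi}, $\lambda_*=\psi(a_\alpha)$ is a finite nonzero eigenvalue. It is simple, because $h_\alpha(\lambda_*)\ne0$ and $\phi_\alpha'(\lambda_*)\ne0$. Lemma~\ref{lem:koebe} gives
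\begin{equation}\label{eq:omit}
 |\lambda_*-\zeta|\ge\tfrac14\rho|p_\alpha||\psi'(a_\alpha)|
 \qquad\text{for every finite }\zeta\in Z_\alpha .
\end{equation}

We prove part (b) first. Its hypothesis says that
\[
 |\phi_\alpha(\mu)-a_\alpha|=|f(\mu)/h_\alpha(\mu)|\le\tau\rho|p_\alpha|,
\]
so the preceding paragraph applies. The growth theorem and \eqref{eq:omit} yield
\[
 |\mu-\lambda_*|\le\frac{4\tau}{(1-\tau)^2}|\lambda_*-\zeta|\le5\tau|\lambda_*-\zeta|
 \qquad\text{for every finite }\zeta\in Z_\alpha .
\]
Taking $\zeta=0$ bounds the eigenvalue error. Next, let $\Gamma$ be a cofactor in row $i$ or column $j$, and split it into at most $N$ linear factors. Each factor changes by a relative amount at most $5\tau$ between $\lambda_*$ and $\mu$. Hence
\[
 |\Gamma(\mu)-\Gamma(\lambda_*)|\le\bigl((1+5\tau)^N-1\bigr)|\Gamma(\lambda_*)|\le10N\tau|\Gamma(\lambda_*)| ,
\]
and this is trivially true if $\Gamma\equiv0$. Define
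\[
 x=\operatorname{adj}\tP(\lambda_*)\,e_i/f(\mu),\qquad
 y^*=e_j^T\operatorname{adj}\tP(\lambda_*)/f(\mu).
\]
These vectors are nonzero because $\Gamma_{ij}(\lambda_*)\ne0$. They are eigenvectors, and they satisfy the stated bounds because $\tP(\mu)^{-1}=\operatorname{adj}\tP(\mu)/f(\mu)$.

For part (a), the chain rule gives
\begin{equation}\label{eq:euler}
 |\lambda f'(\lambda)|=\Bigl|\sum_{\alpha=(i,j,k)}k\,a_\alpha h_\alpha(\lambda)\Bigr|
 \le4N^2\max_\alpha|p_\alpha h_\alpha(\lambda)| .
\end{equation}
Let $\lambda_*$ be any finite nonzero eigenvalue. As $\lambda\to\lambda_*$, the quotient $\lambda f'/f$ tends to infinity. By \eqref{eq:euler}, there is an $\alpha$ for which $f/h_\alpha\to0$ along a sequence. Thus $\phi_\alpha(\lambda_*)=a_\alpha$, and we have seen that this makes $\lambda_*$ simple.

Now take any $\alpha$ with $h_\alpha(\lambda_*)\ne0$. Then $\phi_\alpha(\lambda_*)=a_\alpha$, and the inverse branch through $\lambda_*$ satisfies
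\[
 \psi'(a_\alpha)=-h_\alpha(\lambda_*)/f'(\lambda_*)=\partial\lambda_*/\partial a_\alpha .
\]
The derivative bound is \eqref{eq:omit} with $\zeta=0$. For all other $\alpha$ the derivative vanishes.

Finally, choose $\alpha$ to attain the maximum in \eqref{eq:euler} at $\lambda_*$. Then $|p_\alpha\psi'(a_\alpha)|\ge|\lambda_*|/(4N^2)$. By Lemma~\ref{lem:koebe}, the image of $\psi$ contains the disc of radius $\gamma|\lambda_*|$ about $\lambda_*$. On this image, $\phi_\alpha$ is injective and $h_\alpha$ has no zeros. By \eqref{eq:phi}, $f$ has no other zero there.
\end{proof}

\subsection{Reduction to a scaling problem}

We begin the proof of Proposition~\ref{prop:eval}. Put $x=A^{-1}b$. The first step is the assignment scaling of Olschowka and Neumaier \cite{ON}, adapted to $b$. It uses $O(n^3)$ operations on exponents and commits no rounding errors.

Permute the columns so that the diagonal is a transversal of $W$ with maximal product. Divide row $i$ of $A$, $W$, and $b$ by $W_{ii}$. Every cycle in the directed graph of $W$ now has product at most one. By the Bellman--Ford algorithm, compute
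\[
 \pi_j=\max\,W_{j_0j_1}W_{j_1j_2}\cdots W_{j_{s-1}j_s}b_{j_s},
\]
where the maximum is over all paths of length $s\ge0$ with $j_0=j$. It is attained by a simple path, and $\pi_j\ge b_j$ and $\pi_j\ge W_{jl}\pi_l$ for all $l$.

The equations indexed by $\{j:\pi_j=0\}$ are homogeneous and involve only the unknowns with those indices. Their matrix is almost surely nonsingular, so these unknowns vanish. We delete them and continue to write $n$ for the order. Nothing is deleted if the original $b$ is $\one$.

Replace $A,W,b$ by $D_\pi^{-1}AD_\pi$, $D_\pi^{-1}WD_\pi$, $D_\pi^{-1}b$. None of these transformations affects the spread of the entries or the errors to be bounded. Now all entries of $W$ and $b$ are at most one, $W_{jj}=1$, and every factor along an optimal path equals one. Shifting the diagonal transversal along such a path shows that each numerator in Cramer's rule contains a monomial with coefficient $\pm1$ in variables of weight one. The same is true of $\det A$.

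Let $t\ge64n$ be a power of two between $C_0G^6$ and $2C_0G^6$, with $C_0$ a large absolute constant. Here and in Section~\ref{sec:fast} we exclude $O(n^4)$ events of the type in Lemma~\ref{lem:spread}(a), counting part (b) as $n$ such events. Their total probability is at most $1/G$. The constant $C_1$ is chosen last, so $G^{-C_1}$ is smaller than any fixed power of $1/t$ that we need.

By Lemma~\ref{lem:spread}(b), $\det A$ and the Cramer numerators have moduli at least $t^{-n}$. Their moduli are at most $n^n$. Thus
\begin{equation}\label{eq:range}
 |\det A|\ge t^{-n},\qquad t^{-2n}\le|x_j|\le t^{2n}.
\end{equation}
Each $x_l$ is a quotient of two of these determinants. Lemma~\ref{lem:spread}(a) therefore gives $W_{ij}|\partial x_l/\partial A_{ij}|\le2t|x_l|$. Since $\partial x_l/\partial A_{ij}=-(A^{-1})_{li}x_j$, summation yields
\begin{equation}\label{eq:skeel}
 |A^{-1}|\,W|x|\le t^3|x| .
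\end{equation}

For a vector $c$ of powers of two, choose a vector $r$ of powers of two with $Wc\le r\le8Wc$, and put
\begin{equation}\label{eq:S}
 S=D_r^{-1}AD_c,\qquad s=D_r^{-1}b,\qquad z=D_c^{-1}x .
\end{equation}
Then $Sz=s$ and $\|S\|_\infty\le1$, and $S$ is known with error at most $G^{-C_1}$ in the $\infty$-norm. It suffices to find $c$ such that
\begin{equation}\label{eq:goal}
 |x|\le c\le t|x| .
\end{equation}
Indeed, \eqref{eq:skeel} then gives $\|S^{-1}\|_\infty\le8t^4$, while $1/t\le|z_j|\le1$. Lemma~\ref{lem:qr} supplies every $z_j$, and also $|\det S|$, with relative error at most $1/G$. It supplies the numbers
\[
 W_{ij}|(A^{-1})_{ji}|=(W_{ij}c_j/r_i)\,|(S^{-1})_{ji}|
\]
with absolute error at most $1/G$, because $W_{ij}c_j\le r_i$.

The row scaling $W|x|$ is essentially Skeel's optimal scaling \cite{Skeel}. The difficulty is that it depends on the unknown solution. We give two ways to find it.

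\subsection{Finding the scaling with one-word numbers}

We start from $c=t^{2n}\one$ and maintain the inequality $|x|\le c$. With $S,s,z$ as in \eqref{eq:S}, we then have $\|z\|_\infty\le1$ and $\|s\|_\infty\le1$. Define
\[
 Y=\begin{bmatrix}t^6\,[\,S\ \ {-s}\,]\\ I_{n+1}\end{bmatrix},\qquad
 \beta_j=\max\{|v_j|:\|Yv\|_2\le1\}=\bigl((Y^*Y)^{-1}\bigr)_{jj}^{1/2}.
\]
The eigenvalues of $Y^*Y$ lie between $1$ and $t^{O(1)}$, however badly $S$ is conditioned. Hence Lemma~\ref{lem:qr} gives every $\beta_j$ with small relative error in $O(n^3)$ operations. For $1\le j\le n$, we take as the new $c_j$ a power of two satisfying
\[
 2n\beta_jc_j\le c_j'\le16n\beta_jc_j .
\]

The vector $v=(z,1)$ has $\|Yv\|_2\le\sqrt{n+1}\le2n$. Therefore $|z_j|\le2n\beta_j$, and $|x|\le c'$.

Conversely, let $v=(v',v_0)$ satisfy $\|Yv\|_2\le1$. Then $|v_0|\le1$ and $v'=v_0z+S^{-1}w$ with $\|w\|_2\le t^{-6}$. Hence $\beta_j\le|z_j|+t^{-6}(|S^{-1}|\one)_j$, that is,
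\[
 c'\le16n\bigl(|x|+8t^{-6}|A^{-1}|Wc\bigr).
\]
If $c\le\kappa|x|$, then \eqref{eq:skeel} gives
\[
 c'\le(16n+128nt^{-3}\kappa)|x|\le(16n+\kappa/t)|x| .
\]
By \eqref{eq:range}, we can start with $\kappa=t^{4n}$. After $4n$ steps we have $c\le(32n+1)|x|$, which implies \eqref{eq:goal}. This proves Proposition~\ref{prop:eval} with the bound $O(n^4)$.

\subsection{Finding the scaling in nearly cubic time}\label{sec:fast}

We now border $A$ until it is well conditioned, and then remove half of the remaining border at a time. Random low-rank modifications, and the exchange of dimension for precision, are used in a similar way for integer matrices in \cite{EGV,Storjohann}.

Extend $A$ to a matrix of order $2n$ with independent entries uniform on $[-1,1]$, each of weight one. Let $A_k$ and $W_k$ be the leading submatrices of order $n+k$ of this matrix and its weights. For $0\le k<n$, write
\[
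 A_{k+1}=\begin{bmatrix}A_k&w_k\\ v_k^T&*\end{bmatrix},\qquad
 x_k=A_k^{-1}w_k,\qquad
 \Theta_k=t^{n/(k+1)}\ge t .
\]
Apply Lemma~\ref{lem:spread}(a), for every variable, to each $\det A_k$ and each Cramer numerator of each $x_k$. We claim that, for $0\le k<n$,
\begin{equation}\label{eq:border}
 |A_k^{-1}|W_k|x_k|\le t^3|x_k|,\qquad
 |x_k|\ge t^{-2}\one,\qquad
 \|A_k^{-1}\|_\infty\le\Theta_k^{O(1)} .
\end{equation}

The first bound follows exactly as \eqref{eq:skeel} did. Differentiation with respect to $(w_k)_i$ and $(v_k)_j$, respectively, gives
\[
 |(A_k^{-1})_{ji}|\le t\,|(x_k)_j|,\qquad
 |(x_k)_j|\le t\,|\det A_{k+1}/\det A_k| .
\]
The entries of $A_k$ have modulus at most one, so each row of $A_k^{-1}$ has an entry of modulus at least $1/(2n)$. This proves the second bound.

For the third, let $M_l$ be the largest modulus of an entry of $A_l^{-1}$. The last display and \eqref{eq:range} give
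\[
 \prod_{l=0}^kM_l\le t^{2(k+1)}\frac{|\det A_{k+1}|}{|\det A|}\le t^{2n}(2n)^{2n}t^n\le t^{5n}.
\]
Hence $M_l\le\Theta_k^5$ for some $l\le k$. If $l=k$ we are done. Otherwise, partition
\begin{equation}\label{eq:part}
 A_k=\begin{bmatrix}A_l&U\\V&Z\end{bmatrix},\qquad
 A_k^{-1}=\begin{bmatrix}B_{11}&B_{12}\\B_{21}&B_{22}\end{bmatrix}.
\end{equation}
Every entry of $B_{12}$, $B_{21}$, and $B_{22}$ is a logarithmic derivative of $\det A_k$ with respect to a border entry. Its modulus is therefore at most $t$. The identity $B_{11}=A_l^{-1}(I-UB_{21})$ completes the proof of \eqref{eq:border}.

The procedure works with the rounded matrices $\widehat A_k$ and vectors $\widehat w_k$, which it treats as exact. Scaling the columns of $A_k$ by $|x_k|$ and dividing its rows by $W_k|x_k|$ gives a matrix of norm at most one whose inverse has norm at most $t^3$. It follows from \eqref{eq:border} that $\|\widehat A_k^{-1}\|_\infty\le\Theta_k^{O(1)}$, and that $\widehat x_k=\widehat A_k^{-1}\widehat w_k$ agrees with $x_k$ componentwise to relative error $1/8$. By \eqref{eq:skeel}, the same is true of $\widehat A^{-1}b$ and $x$.

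We shall use iterative refinement with accurately accumulated residuals, in the manner of \cite{Dixon}. Let $S$ have order at most $2n$ and one-word entries, with $\|S\|_\infty\le2$ and $\|S^{-1}\|_\infty\le t^{O(1)}$. After one QR factorization, a system $Sz=s$ can be solved with normwise relative error $t^{-J}$ in $O(Jn^2)$ operations, for $1\le J=O(n)$. Indeed, by Lemma~\ref{lem:qr}, each refinement step divides the residual norm by at least $t$, so $J+O(1)$ steps suffice. We hold the components of the solution and the residual in fixed-point accumulators of $O(J)$ words, dropping bits below $t^{-J-O(1)}\|s\|_\infty$. Each of the $O(n^2)$ products in a residual update occupies $O(1)$ words and is added at the position given by its exponent. Carries are propagated once per step, in $O(nJ)=O(n^2)$ operations.

Call a vector $c$ of powers of two \emph{adapted to $A_k$} if its components and their reciprocals are at most $\Theta_k^{O(1)}$, and if $A_k$, scaled as in \eqref{eq:S}, has an inverse of norm $t^{O(1)}$. The constants are fixed so as to cover two cases, both justified by \eqref{eq:border}. The vector $\one$ is adapted to $A_{n-1}$, because $\Theta_{n-1}=t$. Any $c$ with $|x_k|\le c\le8|x_k|$ is adapted to $A_k$.

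Suppose that we have a vector adapted to $A_k$, with $k\ge1$. Put $l=\lfloor k/2\rfloor$, so that $\Theta_l\le\Theta_k^2$. Partition $\widehat A_k$ and its inverse as in \eqref{eq:part}. The first column of $U$ is $\widehat w_l$, and therefore
\[
 \widehat x_l=-B_{12}B_{22}^{-1}e_1,\qquad
 B_{22}^{-1}=Z-V\widehat A_l^{-1}U .
\]
The matrices $B_{12}$, $B_{22}$, and $B_{22}^{-1}$ have norms at most $\Theta_k^{O(1)}$. To obtain $\widehat x_l$ with absolute error $t^{-2}/8$, it thus suffices to know $B_{12}$ and $B_{22}$ with absolute error $\Theta_k^{-O(1)}$, and to work with numbers of $J=O(n/k)$ words.

Refinement with the scaled $\widehat A_k$ gives these $k-l$ columns of the inverse in $O(n^3+kJn^2)=O(n^3)$ operations. Evaluating the formula for $\widehat x_l$ by Lemma~\ref{lem:qr}, with schoolbook multiword arithmetic, takes $O((k^3+nk)J^2)=O(n^3)$ operations. We now know each component of $x_l$ to relative error $1/4$, which gives a vector adapted to $A_l$.

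Starting from $k=n-1$, we reach a vector adapted to $A_0=A$ in $O(\log2n)$ such steps. One more refinement, with $J=O(n)$, gives $\widehat A^{-1}b$ with absolute error $t^{-2n}/8$. By \eqref{eq:range}, this determines each component of $x$ to relative error $1/4$, and hence a vector satisfying \eqref{eq:goal}. The total cost is $O(n^3\log2n)$. This completes the proof of Proposition~\ref{prop:eval}.

\subsection{Proof of the main theorem}\label{sec:mainproof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first fix the parameters. Let $\mathcal C$ be the family of all cells of levels $\ell_0,\ldots,\ell_1$ contained in the cells activated in step 1. It depends only on $P$ and $\delta$. There are at most $4N$ initial cells, so $|\mathcal C|\le H^{O(1)}$. Choose $L=O(\log H)$ so that
\[
 |\mathcal C|\,(1-10^{-5})^L\le\delta/8 .
\]
For the analysis, draw the test angles for all cells of $\mathcal C$ in advance.

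A \emph{potential call} to Proposition~\ref{prop:eval} is either an evaluation at a test point of a cell of $\mathcal C$, or one of the $2n+1$ systems that step 4 might solve at the center of such a cell. Their number $Q$ is at most $H^{O(1)}$. Once the angles are fixed, the potential calls do not depend on $\tP$. Choose $G=H^{O(1)}$ with
\[
 G\ge\max\bigl(n,\ 8Q/\delta,\ 16(d+1)/\delta,\ 4/\varepsilon,\ 200q\bigr).
\]
Each evaluation point $\lambda$ can be formed with relative error $O(u\log H)$, using $O(\log H)$ operations for the exponential function. The matrix $\tP(\lambda)$ can then be formed in $O(dn^2)$ operations with entrywise error at most $H^{O(1)}uW$. If $C$ is large enough, the hypotheses of Proposition~\ref{prop:eval} hold for every potential call.

We exclude four events, each of probability at most $\delta/8$:
\begin{itemize}
\item the failure of Theorem~\ref{thm:reg};
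\item the failure of Proposition~\ref{prop:trop};
\item the failure of some potential call;
\item the existence of a cell of $\mathcal C$ that contains an eigenvalue but has $X_j<1/2$ for all its angles and all $j$.
\end{itemize}
For the third event we condition on the angles and take a union bound. For the fourth we condition on $\tP$ and use Proposition~\ref{prop:test}(b).

We turn to the eigenvalues. Every computed $X_j$ has error at most $1/20$. Thus every active cell containing an eigenvalue is accepted, and every accepted cell has an eigenvalue in its enlarged region. By Proposition~\ref{prop:trop} and induction on the level, each finite nonzero eigenvalue lies in an accepted cell of level $\ell_1$. The center $\mu$ of any accepted cell of that level is within $12\cdot2^{\ell_1}|\mu|$ of a nonzero eigenvalue $\lambda_l$. Hence
\begin{equation}\label{eq:close}
 |\mu-\lambda_l|\le\varepsilon_0|\lambda_l| .
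\end{equation}
Two centers associated with the same eigenvalue differ by at most $3\varepsilon_0|\mu|$. By Theorem~\ref{thm:reg}(a), centers associated with different eigenvalues differ by at least $\gamma|\mu|/2$. Step 3 therefore lists exactly one center for each of the $m$ finite nonzero eigenvalues.

Next consider step 4 at a center satisfying \eqref{eq:close}. The quotient $\mu f'(\mu)/f(\mu)$ is the sum of $\mu/(\mu-\lambda)$ over the zeros $\lambda$ of $f$. The term for $\lambda_l$ has modulus at least $1/(2\varepsilon_0)$, and every other term has modulus at most $4/\gamma$. With $A=\tP(\mu)$, we obtain
\[
 \frac1{4\varepsilon_0}\le\Bigl|\frac{\mu f'(\mu)}{f(\mu)}\Bigr|
 =\bigl|\operatorname{tr}\bigl(A^{-1}\mu\tP'(\mu)\bigr)\bigr|
 \le d\sum_{i,j}W_{ij}|(A^{-1})_{ji}| .
\]
The summands are computed with absolute error at most one. The selected pair therefore has $W_{ij}|(A^{-1})_{ji}|\ge1/(8n^2d\varepsilon_0)$. By \eqref{eq:W}, some $\alpha=(i,j,k)$ satisfies
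\[
 |p_\alpha\mu^k(A^{-1})_{ji}|\ge\frac1{128N^2\varepsilon_0}=\frac1{\tau\rho},
 \qquad\tau=\frac{\varepsilon\gamma}{40N}.
\]
Theorem~\ref{thm:reg}(b) now applies. Its eigenvalue $\lambda_*$ satisfies
\[
 |\lambda_*-\lambda_l|\le(10\tau+\varepsilon_0)|\lambda_l|<\gamma|\lambda_l| ,
\]
so $\lambda_*=\lambda_l$. The vectors $A^{-1}e_i$ and $A^{-*}e_j$ are within componentwise relative error $\varepsilon/4$ of eigenvectors $x_l$ and $y_l$. They are computed with componentwise relative error at most $1/G\le\varepsilon/4$. This proves part (a), with the three output errors bounded by $\varepsilon$ in place of $\delta$.

For part (b), write $\widehat\lambda_l=\lambda_l(1+\epsilon_\lambda)$ and $(\widehat x_l)_j=(x_l)_j(1+\epsilon_j)$, with $|\epsilon_\lambda|,|\epsilon_j|\le\varepsilon$. The pair $(\widehat\lambda_l,\widehat x_l)$ is exact for the polynomial with entries
\[
 a_{(i,j,k)}\,(1+\epsilon_\lambda)^{-k}(1+\epsilon_j)^{-1}.
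\]
Their relative distance from the entries of $P$ is at most
\[
 \tfrac12\delta+\tfrac54\bigl((1-\varepsilon)^{-d-1}-1\bigr)\le\delta .
\]
The argument for left eigenvectors is the same.

It remains to count operations. Each eigenvalue lies in $O(1)$ enlarged regions per level, so $O(N)$ cells are tested at each of the $O(\log H)$ levels. A test makes $O(Lq\log2N)=O(\log^3H)$ calls. There are thus $O(N\log^4H)$ calls in all, including those in step 4. Each costs $O(dn^2+\log H)$ operations to prepare, and $O(n^3\log2n)$ or $O(n^4)$ operations to execute. Steps 1 and 3 cost $O(N(dn^2+n^3))$ and $O(N^2)$ operations. These bounds give the stated totals. They hold on every run if we stop whenever the operation budget is exceeded or an operation is undefined, which happens only on the excluded events.
\end{proof}

\end{document}
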